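# On qc rigidity of the Mandelbrot set and of its copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The straightening homeomorphisms between copies of the Mandelbrot set $\mathcal M$ are built from the dynamics, and their local dilatation is bounded by that of the hybrid conjugacies. We prove a converse which assumes no compatibility with the dynamics. Every quasiconformal homeomorphism between open pieces of $\mathcal M$, or of copies of $\mathcal M$ in arbitrary analytic families, preserves rotation numbers on the boundary of each hyperbolic component. If it is $K$-quasiconformal near such a boundary point, other than the root, then the conjugacy between the two little Julia sets is locally $K$-quasiconformal off the critical orbit. It follows that satellite copies with different denominators admit no quasiconformal homeomorphism at all; Lomonaco and Petersen had excluded the Douady–Hubbard homeomorphism. The denominator turns out to be an integer value of a real invariant, and the quadratic rational maps contain a continuum of pairwise inequivalent copies of $\mathcal M$.

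## 1 Introduction

Let $Q_c(z)=z^2+c$, and let $J_c$ be its Julia set. The Mandelbrot set $\mathcal M$ is the set of $c$ for which $J_c$ is connected. Each hyperbolic component $W$ of $\mathcal M$ is the main component of a small copy $\mathcal M_W$, and straightening gives a homeomorphism $\chi_W:\mathcal M_W\to\mathcal M$ ([DH2], [Ha]). The copy is a *satellite* of rotation number $p/q$ if $W$ is attached to another component at internal angle $p/q$. Otherwise it is *primitive*.

Lyubich [Ly] proved that $\chi_W$ is quasiconformal for primitive copies, and locally quasiconformal off the root for satellites. Lomonaco and Petersen studied the Douady–Hubbard homeomorphism $\chi_{W'}^{-1}\circ\chi_W$ between two satellites. It is not quasiconformal if the denominators differ [LP1], and it is quasiconformal if they agree [LP2]. The positive results pass from dynamics to parameters: a bound on the dilatation of a hybrid conjugacy gives a local bound for the map in parameter space [LP2, Section 3].

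These theorems concern one particular homeomorphism, and there are many others. Branner and Fagella [BF] constructed homeomorphisms between limbs which change periods, and Jung [J] constructed uncountably many self-homeomorphisms of $\mathcal M$. The classification of satellites by denominator is stated in [LP2, Corollary 1.2]. Its "only if" part is deduced from [LP1], whose theorem is about the Douady–Hubbard homeomorphism. To exclude all other maps, one has to recover the dynamics from the shape of the set. For conformal maps, Luo [Lu] showed that $\mathcal M$ has no nontrivial local symmetry. In this paper we recover the dynamics from an arbitrary quasiconformal map.

More precisely, a *copy* of $\mathcal M$ is a compact set $\mathcal N\subset\mathbb C$ with a homeomorphism $\chi:\mathcal N\to\mathcal M$, together with quadratic-like maps $f_\lambda$ for all $\lambda\in\mathcal N$ other than the *root* $\chi^{-1}(1/4)$. We require that near each such $\lambda$ these maps extend to an analytic family with connectedness locus $\mathcal N$ and straightening map $\chi$. The set $\mathcal M$ itself and all its small copies are examples.

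A boundary point of a hyperbolic component $W$ has *internal angle* $\theta$ if the corresponding cycle has multiplier $e^{2\pi i\theta}$. We write $c(\theta)$ for this point on the main component $H_0$ of $\mathcal M$. If $W\subset\mathcal N$ has period $k$ and $\lambda\in\partial W$ has internal angle $\theta\ne0$, then $f_\lambda^k$ has a quadratic-like restriction around the critical point which is hybrid equivalent to $Q_{c(\theta)}$. We call it the *$W$-renormalization* of $f_\lambda$.

For a map $h$ defined on a plane set, let $K_h(\lambda)$ be the infimum of the $K$ such that $h$ agrees near $\lambda$ with a $K$-quasiconformal map of a plane neighbourhood of $\lambda$. We call $h$ *locally quasiconformal* if $K_h$ is finite everywhere. Finally, $\operatorname{dist}$ denotes the hyperbolic distance of curvature $-1$ on $\mathbb C\setminus\overline{\mathbb D}$.

**Theorem 1.1.** *Let $\mathcal N,\mathcal N'$ be copies of $\mathcal M$. Let $h:U\to U'$ be a locally quasiconformal homeomorphism between relatively open subsets which do not contain the roots. Let $\lambda\in U$ be the point of internal angle $\theta\neq0$ on a hyperbolic component $W$.*

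1. *The map $h$ sends the points of $W$ near $\lambda$ into a hyperbolic component $W'$, and $h(\lambda)$ is the point of internal angle $\theta$ on $W'$.*
2. *Let $F$ and $F'$ be the $W$- and $W'$-renormalizations at $\lambda$ and $h(\lambda)$, and let $\phi$ be a hybrid conjugacy from $F$ to $F'$. Let $K>K_h(\lambda)$. Near every point of $J(F)$ outside the critical orbit there is a $K$-quasiconformal map which coincides with $\phi$ on $J(F)$.*
3. *If $\kappa$ and $\kappa'$ are the multipliers of corresponding repelling cycles of $F$ and $F'$, then*
$$\operatorname{dist}(\kappa,\kappa')\le\log K_h(\lambda).$$

The points to which the theorem applies are dense in $\partial\mathcal N$.

Let $\lambda_\theta$ be the point of internal angle $\theta$ on the main component of a copy, and let $\kappa(\theta)$ be the multiplier of the $\beta$-fixed point of $f_{\lambda_\theta}$. We say that the copy has *slope* $\sigma>0$ if
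$$\frac1{1-\kappa(\theta)}+\frac{\sigma}{1-e^{2\pi i\theta}}=O(1)\qquad\text{as }\theta\downarrow0.\tag{1.1}$$

**Corollary 1.1.** *Let $\mathcal N,\mathcal N'$ be copies with slopes $\sigma\ne\sigma'$. There is $C>0$ such that every homeomorphism $h:\mathcal N\to\mathcal N'$ which is locally quasiconformal off the root satisfies*
$$K_h(\lambda_\theta)\ge C\,\theta^{-2}$$
*for all small $\theta>0$. In particular the slope is a quasiconformal invariant.*

*Proof.* By Theorem 1.1(1) and continuity, $h$ maps the main component onto a hyperbolic component $W'$ and preserves all internal angles. The root of the main component does not disconnect the copy, while the root of any other component does. So $W'$ is the main component of $\mathcal N'$.

Let $\Lambda,\Lambda'$ be the principal logarithms of $\kappa(\theta),\kappa'(\theta)$. By (1.1),
$$w:=\frac1\Lambda=\frac{i\sigma}{2\pi\theta}+O(1),\qquad w':=\frac1{\Lambda'}=\frac{i\sigma'}{2\pi\theta}+O(1).$$
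Since $\Lambda,\Lambda'$ are small, $d=\operatorname{dist}(\kappa(\theta),\kappa'(\theta))$ is their distance in the right half-plane. Inversion is an isometry of this half-plane. Hence Theorem 1.1(3) gives
$$K_h(\lambda_\theta)\ge e^d\ge\cosh d=1+\frac{|w-w'|^2}{2\operatorname{Re}w\operatorname{Re}w'}\ge C\theta^{-2}.\qquad\square$$

**Corollary 1.2.** *For two small copies of $\mathcal M$ the following are equivalent:*

1. *some homeomorphism between them is quasiconformal;*
2. *the Douady–Hubbard homeomorphism between them is quasiconformal;*
3. *both are primitive, or both are satellites with the same denominator.*

*Proof.* By [Ly] and [LP2], (3) implies (2), and (2) obviously implies (1).

At the root of a satellite of denominator $q$, exactly $q+1$ fixed points of the relevant iterate merge. One is the little $\beta$-fixed point. The other $q$ belong to the cycle of multiplier $e^{2\pi i\theta}$. The sum of their holomorphic indices is an integral over a fixed contour, so it stays bounded. Thus the slope is $q$. In the same way a primitive copy has slope $1$. By Corollary 1.1, (1) implies (3). $\square$

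**Corollary 1.3.** *The germs $(\mathcal M,c(\theta))$, $0<\theta<1$, are pairwise inequivalent under quasiconformal maps.*

*Proof.* The only hyperbolic component on which $c(\theta)$ has a nonzero internal angle is $H_0$. Apply Theorem 1.1(1). $\square$

Inside $\mathcal M$ the slope is an integer, but in general it need not be. For real $\sigma\ge1$ consider the quadratic rational maps
$$R_{\sigma,\rho}(z)=\frac{z(z+\rho)}{1+\mu z},\qquad \mu=\frac{\sigma-1}{\sigma-\rho},\qquad \operatorname{Re}\rho<1 .$$
Let $\mathcal M^\sigma$ consist of the point $1$ and of all $\rho$ for which the Julia set is connected. For $\sigma=1$ this is one half of the logistic Mandelbrot set.

**Theorem 1.2.** *For every $\sigma\ge1$, the set $\mathcal M^\sigma$ is a copy of $\mathcal M$ with main component $\mathbb D$ and slope $\sigma$. Consequently no two of these sets are quasiconformally homeomorphic.*

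**Remark 1.1.** We do not prove that $\mathcal M^q$ is quasiconformally equivalent to the satellites of denominator $q$. Also, our argument uses the cyclic order of branches in the plane. It does not cover quasisymmetric maps which have no local extension to the plane.

### 1.1 Strategy of the proof

Near a Misiurewicz parameter, $\mathcal M$ is asymptotically similar to the Julia set (Tan Lei [T]). Magnifying $h$ there produces a quasiconformal map between pieces of two Julia sets, with no loss in dilatation. Luo [Lu] used such limit models for conformal maps. In our setting the limit map has no evident relation to the dynamics.

We therefore magnify at special parameters, the tips of the satellite copies attached to $W$ at internal angles $p/n$. In the little Julia set of such a tip, branch points have $n$ or $2n$ arms. Many points can be reached by a path which goes straight through every point with $2n$ arms and makes prescribed turns at the points with $n$ arms. A plane homeomorphism must respect this description. Hence, up to iterates, it agrees with the conjugacy at all these points. This is Section 2.

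In Section 3 we show that $h$ sends tips to tips, which gives part (1). In Section 4 we let $p/n\to\theta$ with $n\to\infty$. The rigid points become dense in the Julia set, which gives part (2). Part (3) then follows by comparing the tori at repelling cycles, the obstruction used in [LP1]. Theorem 1.2 is proved in Section 5.

### 1.2 Preliminaries

#### 1.2.1 Quadratic-like maps and the Mandelbrot set

We use the following facts from [DH1], [Hu], [Mi] and [S].

**(M1)** The internal angle parametrizes the Jordan curve $\partial W$. The components of $\mathcal M\setminus\overline W$ are the limbs $L_W(p/n)$, one at each rational internal angle $p/n\ne0$, and, if $W\ne H_0$, one more at the root. Each is open in $\mathcal M$, and its closure adds only the point of attachment. The diameter of $L_W(p/n)$ tends to $0$ as $n\to\infty$.

**(M2)** Misiurewicz parameters form a dense subset of $\partial\mathcal M$. For such a parameter $c$, the sets $\mathcal M\setminus\{c\}$ and $J_c\setminus\{c\}$ have the same finite number of components.

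**(M3)** (Branch Theorem.) Given three Misiurewicz parameters, there is a set $X$ such that no component of $\mathcal M\setminus X$ contains two of them, where $X$ is either a Misiurewicz point or the closure of a hyperbolic component.

We also use two facts from [DH2]. First, any two quasiconformal conjugacies between quadratic-like maps with connected Julia sets agree on the Julia set. Second, suppose $\lambda_j\to\lambda$ in the connectedness locus of an analytic family. Then the hybrid conjugacies from $Q_{\chi(\lambda_j)}$ to $f_{\lambda_j}$ can be chosen so that a subsequence converges, near the filled Julia set, to a quasiconformal conjugacy from $Q_{\chi(\lambda)}$ to $f_\lambda$.

#### 1.2.2 Misiurewicz Julia sets

Let $c$ be a Misiurewicz parameter and $Q=Q_c$. Then $J_c$ is a dendrite, so two points are joined by a unique arc $[x,y]$, which is small if $x,y$ are close. The *arms* at $z$ are the components of $J_c\setminus\{z\}$, and their number is the *valence* $v(z)$. We have $v(Qz)=v(z)$ for $z\neq0$, and $v(0)=2v(c)$ and $v(\beta)=1$. An iterated preimage $z\in Q^{-m}(a)$ is *regular* if $(Q^m)'(z)\ne0$.

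The following facts are standard ([DH1], [Th], [Mi], [Ha]).

**(D1)** Some iterate of any arc in $J_c$ contains $0$. Every point of valence at least $3$ is preperiodic. The periodic ones lie in the Hubbard tree, and $c$ is an endpoint of this tree.

**(D2)** If $c\in L_W(p/n)$ and $W$ has period $k$, then $Q$ has a cycle of period $k$ whose points have valence $n$. The germs of its $kn$ arms are permuted cyclically.

**(D3)** Let $c\in\mathcal M_W$, and let $J^W\ni0$ be the little Julia set. The components of $J_c\setminus J^W$ are attached at iterated preimages of the little $\beta$-fixed point. A cycle of valence greater than $\max(k,2)$ meets $J^W$ at a point other than the little $\beta$-fixed point.

The reason for the last statement is that any other orbit portrait is also present at the centre of $W$, whose critical orbit has only $k$ points.

**(D4)** If $c\ne-2$, the regular iterated preimages of any cycle are dense in $J_c$.

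For (D4) it suffices to find one regular preimage outside the critical orbit. The map $Q$ identifies only one pair of points of that orbit. So for $a$ in the cycle we can take $-a$, unless $-a=Q^j(0)$. If $j\ge2$, take $-Q^{j-1}(0)$. If $j=1$, then $a$ is not fixed, as $c\neq-2$, and we use another point of the cycle.

A *local isomorphism* from $J$ to $J'$ is an orientation preserving homeomorphism $g:V\to V'$ between open plane sets, with $J\cap V\ne\emptyset$ and $g(J\cap V)=J'\cap V'$. It preserves valences and the cyclic order of the germs of arms.

#### 1.2.3 Quasiconformal maps and multipliers

Quasiconformal maps preserve orientation. We use freely the compactness of normalized $K$-quasiconformal maps.

**Lemma 1.1.** *Let $\phi$ be an orientation preserving local conjugacy between two repelling fixed points with multipliers $\kappa,\kappa'$. Suppose a $K$-quasiconformal germ $G$ agrees with $\phi$ on a nondegenerate continuum containing the fixed point. Then $\operatorname{dist}(\kappa,\kappa')\le\log K$.*

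*Proof.* Use linearizing coordinates, and take the continuum $C\ni0$ small. Lift $\phi,G$ by the exponential to maps $\tilde\phi,\tilde G$ of a left half-plane. There are logarithms $\Lambda,\Lambda'$ of $\kappa,\kappa'$ with $\tilde\phi(w-\Lambda)=\tilde\phi(w)-\Lambda'$. Let $A$ be the real linear map with $A(2\pi i)=2\pi i$ and $A(\Lambda)=\Lambda'$. Then $\tilde\phi-A$ is bounded.

The function $\tilde G-\tilde\phi$ descends to a punctured disc and takes values in $2\pi i\mathbb Z$ on $C\setminus\{0\}$. It is therefore constant on a component of $C\setminus\{0\}$, and such a component meets every small circle about $0$. So $\tilde G-A$ is bounded on a set which meets every vertical segment of length $2\pi$ far to the left.

It follows that the $K$-quasiconformal maps $\tilde G(tw)/t$, which form a normal family, converge to $A$ on the left half-plane as $t\to\infty$. Thus $A$ is $K$-quasiconformal. Its dilatation is the exponential of the hyperbolic distance between $\Lambda$ and $\Lambda'$ in the right half-plane. $\square$

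## 2 Pruning in dynamical space

Fix a reduced fraction $p/n$ with $n\ge3$. In a Misiurewicz Julia set, call a point of valence $n$ a *node*.

An oriented arc passing through $z$ arrives by one arm and leaves by another. Its *turn* at $z$ is the number of counterclockwise steps from the first arm to the second. We call an arc

- *taut*, if its turn is $v(z)/2$ at every interior point $z$ which is not a node;
- *straight*, if it is taut and has no interior node.

Local isomorphisms preserve these notions. In particular so do $z\mapsto-z$, and $Q$ away from $0$. The arc $[z,-z]$ is symmetric, so it passes through $0$ with turn $v(0)/2$. Hence $Q$ is injective on any arc which does not have $0$ in its interior.

Two arcs leaving a point by the same arm are either nested, or part at a point where their turns differ. We apply this to arcs whose nodes accumulate at most at the terminal point, and obtain:

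> $(*)$ Two taut arcs which leave a point by the same arm and make the same sequence of turns at their nodes are nested. In particular, each arm contains at most one straight arc from that point to a node.

### 2.1 The tips of the main satellites

Let $b_W(p/n)$ be the *tip* of the satellite copy attached to $W$ at internal angle $p/n$, that is, the parameter which straightens to $-2$. We write $c_{p/n}=b_{H_0}(p/n)$, so that $b_W(p/n)=\chi_W^{-1}(c_{p/n})$.

In this subsection $c=c_{p/n}$ and $J=J_c$. The fixed point $\alpha$ has arms $A_0\ni0$, $A_1\ni c,\dots,A_{n-1}$. For $j\neq0$, the map $Q$ sends each of $A_j$ and $-A_j$ homeomorphically onto $A_{j+1}$, with indices modulo $n$. Thus $\beta\in-A_{n-1}\subset A_0$.

We have $Q^n(0)=-\alpha$. So $Q^n$ maps each half of $I=[\alpha,-\alpha]$ homeomorphically onto $I$, and $0$ is its only critical point on $I$. The Hubbard tree is the star
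$$\mathcal T=I\cup Q(I)\cup\dots\cup Q^{n-1}(I).$$

For $z\ne\alpha$ put $T(z)=\{y\in J: z\in[\alpha,y]\}$. We claim that
$$z\notin I\quad\Longrightarrow\quad Q:T(z)\to T(Qz)\ \text{ is a homeomorphism.}\tag{2.1}$$
Indeed, $T(z)$ is then disjoint from $I$, so $Q$ is injective on it. The image consists of $Qz$ and all but one of its arms, and it does not contain $\alpha$.

**Lemma 2.1.** *For $c=c_{p/n}$ the following hold.*

1. *The nodes are the regular iterated preimages of $\alpha$. Every other point has valence $1$, $2$ or $2n$.*
2. *The legs of $\mathcal T$ are straight, and every arc issuing from a node begins with a straight arc.*
3. *An arc joining two points of valence at least $2$ contains finitely many nodes.*
4. *If $y$ is an iterated preimage of $\beta$ whose orbit avoids $A_1$, then $[\alpha,y]$ is taut and its nodes form a sequence converging to $y$. All turns of $[\alpha,\beta]$ at nodes are equal.*

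*Proof.* By (2.1) and (D1), the orbit of any point of valence at least $2$ enters $I$. The set $Q^m([x,y])$ lies in the convex hull in $J$ of $Q^mx$, $Q^my$ and the critical orbit. So if $v(x),v(y)\ge2$, then $Q^m([x,y])\subset\mathcal T$ for large $m$.

(1) If $v(z)\ge3$, apply this to three short arcs issuing from $z$. Either the orbit of $z$ passes through $0$, and then $v(z)=2n$, or $z$ is a regular preimage of the only branch point $\alpha$ of $\mathcal T$.

(2) Let $z$ be an interior point of $I$ with $v(z)\ge3$. Its $Q^n$-orbit stays in $I$ and reaches $\alpha$, so it passes through $0$. Thus a local isomorphism carries $(I,z)$ to $(I,0)$. At $0$ the valence is $2n$ and the turn is $n$. So $I$ is straight, and hence so are the other legs. The second assertion follows from (1).

(3) Nodes map to nodes, and $\mathcal T$ contains finitely many of them.

(4) The map $Q$ sends $[-\alpha,\beta]$ homeomorphically onto $[\alpha,\beta]=I\cup[-\alpha,\beta]$. Let $x_0=-\alpha$, and let $x_{i+1}\in[-\alpha,\beta]$ be the preimage of $x_i$. The $x_i$ are nodes. They converge monotonically to a fixed point, which must be $\beta$. Each arc $[x_i,x_{i+1}]$ is a regular preimage of $I$, and the turn at $x_i$ equals the turn at $x_0$. This settles the case $y=\beta$.

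Now argue by induction along the orbit of $y$. Since $Qy\notin A_1$, we have $y\in\pm A_j$ for some $j\ne0$. If $y\in A_j$, then $[\alpha,y]$ is a regular preimage of $[\alpha,Qy]$. If $y\in-A_j$, then $[\alpha,y]$ consists of $I$ followed by such a preimage. $\square$

**Proposition 2.1.** *Let $g$ be a local isomorphism from $J$ to itself. After pre- and post-composition with univalent branches of positive or negative iterates of $Q$, it becomes a germ at $\beta$ with the following property. It fixes every iterated preimage of $\beta$ which is close enough to $\beta$ and whose orbit avoids $A_1$.*

*Proof.* The critical orbit avoids $\beta$, so all iterated preimages of $\beta$ are regular. Choose one, $y$, in the domain of $g$, and let $y'=g(y)$. Both points have valence $1$. By Lemma 2.1(4), a terminal part of $[\alpha,y']$ is taut, has nodes converging to $y'$, and makes at each of them the same turn as $[\alpha,\beta]$.

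Take a node $z$ interior to this terminal part. Its orbit consists of nodes, so it first enters $I$ at $-\alpha$, say at time $m$. By (2.1), $Q^m$ maps $T(z)$ homeomorphically onto $T(-\alpha)$, without critical points. Therefore $Q^m([z,y'])$ and $[-\alpha,\beta]$ are taut, leave $-\alpha$ by the same arm, and make the same turns. By $(*)$ they are nested. Both end at points of valence $1$, so $Q^m(y')=\beta$.

We may thus assume that $g$ fixes $\beta$. It preserves the unique germ of arc at $\beta$, and hence shifts the nodes $x_i$ by a constant index. After composing with a local iterate of $Q$, we have $g(x_i)=x_i$ for large $i$.

The sets $T(x_i)$ are neighbourhoods of $\beta$ in $J$ which shrink to $\beta$. Fix a large $i$. The map $g$ fixes the germ of one arm at $x_i$ and preserves the cyclic order, so it fixes all of them. Let $y\in T(x_i)$ be as in the statement. By Lemma 2.1(4) and $(*)$, the arcs $[x_i,y]$ and $g([x_i,y])$ are nested. Their terminal points have valence $1$, so $g(y)=y$. $\square$

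### 2.2 The tips of arbitrary satellites

Let $W,W'$ have periods $k,k'$, and assume $n>\max(k,k',2)$. Put $b=b_W(p/n)$ and $b'=b_{W'}(p/n)$. The little Julia sets $J^W\subset J_b$ and $J^{W'}\subset J_{b'}$ are copies of $J_{c_{p/n}}$. We denote their $\alpha$-fixed points by $\alpha_W$ and $\alpha_{W'}$.

**Lemma 2.2.**

1. *A point of $J_b$ of valence greater than $\max(k,2)$ has valence $n$ or $2n$. The nodes are the regular iterated preimages of $\alpha_W$, and every arc issuing from a node begins with a straight arc.*
2. *After composition with univalent branches of iterates, any local isomorphism from $J_b$ to $J_{b'}$ restricts to a local isomorphism from $J^W$ to $J^{W'}$.*

*Proof.* By (D3), a point of $J^W$ which is not an iterated preimage of the little $\beta$-fixed point has the same arms, as germs, in $J^W$ and in $J_b$. So (1) follows from (D1), (D3) and Lemma 2.1.

For (2), the domain contains a node by (D4), and its image is a node. By (1) we may assume that the local isomorphism sends $\alpha_W$ to $\alpha_{W'}$.

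If $y\notin J^W$, the arc $[\alpha_W,y]$ leaves $J^W$ at an iterated preimage of the little $\beta$-fixed point. By Lemma 2.1(4), applied to $\beta$, it contains infinitely many nodes. Together with Lemma 2.1(3), this shows that $J^W$ is the closure of the set of $y\in J_b$ for which $[\alpha_W,y]$ contains finitely many nodes. Near $\alpha_W$ this description is preserved by the local isomorphism. $\square$

**Lemma 2.3.** *Let $c\in L_{W'}(p/n)$ be a Misiurewicz parameter with $v(c)=n$. If there is a local isomorphism from $J_b$ to $J_c$, then $c=b'$.*

*Proof.* Write $Q=Q_c$ and $N=k'n$. Let $\mathcal O$ be the cycle of nodes given by (D2). By (D4) and Lemma 2.2(1), there is a straight arc issuing from a point of $\mathcal O$. Iterate it until it first contains $0$. We obtain a straight arc $[a,0]$ with $a\in\mathcal O$. Since $v(0)=2n$, the symmetric arc $I=[a,-a]$ is straight too.

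Let $j\ge1$ be the first time that $0\in Q^j(I)$. For $1\le i\le j$, the set $Q^i(I)=[Q^ia,Q^i0]$ is a straight arc between two nodes.

The arcs $[a,0]$ and $[Q^ja,0]$ lie in the Hubbard tree. Since $c$ is an endpoint of this tree, the tree meets only the two arms at $0$ which $I$ uses. By $(*)$, applied at $0$, we get $Q^j(I)=I$. As $-a$ is not periodic, $Q^ja=a$.

So $Q^j$ fixes the germ of an arm at $a$, and $N$ divides $j$ by (D2). On the other hand $Q^N(I)$ is a straight arc from $a$ to a node in that same arm, so it equals $I$. Hence $j=N$.

Thus $Q^N$ folds $I$ onto itself, with $0\mapsto-a\mapsto a$, and the intermediate images avoid $0$. So $Q$ is renormalizable about the orbit portrait of $\mathcal O$ [Mi, §8], with little Julia set $I$. Therefore $c$ is the tip of the corresponding satellite copy. $\square$

## 3 Grafting in parameter space

From now on $h,\lambda,W,\theta$ are as in Theorem 1.1.

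### 3.1 From parameters to Julia sets

The next proposition rests on Tan Lei's similarity theorem [T]. We include the argument, since we need it for general families and without transversality.

**Proposition 3.1.** *Suppose that $\lambda_0\in U$ and $\lambda_0'=h(\lambda_0)$ are Misiurewicz parameters, and let $K>K_h(\lambda_0)$. Then there is a $K$-quasiconformal local isomorphism between their Julia sets.*

*Proof.* The critical orbit of $f_{\lambda_0}$ lands on a repelling periodic point. For $t$ near $\lambda_0$, let $\kappa_t$ be the multiplier of its continuation and $\ell_t$ a linearizing coordinate, holomorphic in $t$. Let $w(t)$ be the $\ell_t$-coordinate of the corresponding point of the critical orbit.

The local image under $\ell_t$ of the filled Julia set extends uniquely to a closed set $\mathcal J_t\subset\mathbb C$ with $\kappa_t\mathcal J_t=\mathcal J_t$. We have $t\in\mathcal N$ if and only if $w(t)\in\mathcal J_t$. Since $\lambda_0\in\partial\mathcal N$, the function $w$ vanishes at $\lambda_0$ to a finite order $d$.

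Given $r_j\downarrow0$, choose integers $m_j$ with $1\le|\kappa_{\lambda_0}|^{m_j}r_j^d<|\kappa_{\lambda_0}|$. Then $m_jr_j\to0$. So along a subsequence, with $t=\lambda_0+r_ju$,
$$\kappa_t^{m_j}w(t)\longrightarrow Au^d,\qquad A\ne0,$$
locally uniformly in $u$. We claim that $(\mathcal N-\lambda_0)/r_j$ converges to
$$\Sigma=\{u:Au^d\in\mathcal J_{\lambda_0}\}.$$
Every limit point lies in $\Sigma$, because filled Julia sets are upper semicontinuous. Conversely, repelling periodic points are dense in the filled Julia set of $f_{\lambda_0}$ and move holomorphically. By Hurwitz's theorem, a dense subset of $\Sigma$ consists of limits.

Now extend $h$ to a $K$-quasiconformal map near $\lambda_0$, and put $r_j'=|h(\lambda_0+r_j)-\lambda_0'|$. Along a further subsequence, the maps
$$u\longmapsto\frac{h(\lambda_0+r_ju)-\lambda_0'}{r_j'}$$
converge to a $K$-quasiconformal homeomorphism of $\mathbb C$ fixing $0$. We may also assume that $(\mathcal N'-\lambda_0')/r_j'$ converges to a set $\Sigma'$ of the same form. The limit map sends $\Sigma$ onto $\Sigma'$. Near small nonzero points, these two sets are conformal images of pieces of the two Julia sets. $\square$

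### 3.2 Tips go to tips

**Lemma 3.1.** *If $\mathcal M\setminus\{c\}$ has finitely many components, and at least three, then $c$ is a Misiurewicz parameter.*

*Proof.* Each component is open in $\mathcal M$ and meets $\partial\mathcal M$, so it contains a Misiurewicz point. Choose such points in three components, and let $X$ be given by (M3). If $c\notin X$, two of these components together with $c$ form a connected set missing $X$, which is impossible. So $c\in X$. By (M1), a point in the closure of a hyperbolic component cuts $\mathcal M$ into at most two pieces. Hence $X=\{c\}$. $\square$

**Proposition 3.2.** *Near $\lambda$, the map $h$ sends $W$ into a hyperbolic component $W'$ and preserves internal angles on the boundary. Moreover $h(b_W(p/n))=b_{W'}(p/n)$ whenever $p/n$ is close to $\theta$ and $n$ is large.*

*Proof.* We identify both copies with $\mathcal M$ by straightening. Hybrid conjugacies preserve orientation. So Proposition 3.1 provides local isomorphisms between the corresponding polynomial Julia sets.

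*Step 1: branch points.* Choose a Jordan domain $D\subset W$ with $\overline D\subset U$, such that $\partial D\cap\partial W$ is an arc $\Gamma$ having $\lambda$ in its interior. Since $h$ preserves interior points, $h(D)$ lies in a component $W'$ of the interior of $\mathcal M$, and $h(\Gamma)\subset\partial W'$.

All but finitely many limbs $L=L_W(p/n)$ attached to $\Gamma$ have closure in $U$. Consider such a limb, attached at $x$. The set $h(L)$ is connected and open in $\mathcal M$, with relative boundary $\{h(x)\}$. So it is a component of $\mathcal M\setminus\{h(x)\}$, and it does not contain $W'$.

The set $\mathcal M$ is the union of the continua $\overline L$ and $\mathcal M\setminus L$, which meet in one point. So a point of $L$ cuts $\mathcal M$ and $\overline L$ into the same number of pieces, and likewise for $h(L)$. By (M2) and Lemma 3.1, for $n\ge3$ the point $c=h(b_W(p/n))$ is a Misiurewicz parameter with $v(c)=n$.

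*Step 2: $W'$ is hyperbolic.* Apply (M3) to three such points, coming from limbs $L_1,L_2,L_3$. Suppose $X\ne\overline{W'}$.

Then $X$ meets at most one of the disjoint sets $h(\overline{L_i})$. This is clear if $X$ is a point. If $X$ is a closed hyperbolic component meeting two of them, it contains their two points of attachment. These lie on $\partial W'$, whereas $\overline{W'}\cap X$ has at most one point by (M1).

So $W'$ and two of the sets $h(\overline{L_i})$ form a connected set missing $X$, a contradiction. Hence $X=\overline{W'}$, and $W'$ is hyperbolic.

Therefore $h$ induces an increasing homeomorphism $\eta$ between intervals of internal angles. Applying Step 1 also to $h^{-1}$, we see that, with finitely many exceptions, $h$ matches the limbs attached to $\Gamma$ with the limbs attached to $h(\Gamma)$.

*Step 3: denominators.* Suppose $h(L_W(p/n))=L_{W'}(r/m)$ with $n,m>\max(k,k',2)$, and let $c=h(b_W(p/n))$. By (D2) and (D4), points of valence $m$ are dense in $J_c$. Proposition 3.1 and Lemma 2.2(1) give $m\in\{n,2n\}$. Symmetrically $n\in\{m,2m\}$. So $m=n$.

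For a large prime $n$, the map $\eta$ thus matches, in order, the fractions of denominator $n$ in the two intervals. So $\eta(t)-t$ varies by $O(1/n)$ on these fractions. Letting $n\to\infty$ shows that $\eta$ is a translation. Its amount lies in $\frac1n\mathbb Z$ for all large primes $n$. Hence $\eta$ is the identity modulo $1$.

Finally, Proposition 3.1 and Lemma 2.3 give $c=b_{W'}(p/n)$. $\square$

This proves Theorem 1.1(1).

## 4 Harvesting on the boundary of a hyperbolic component

Choose reduced fractions $p_j/n_j\to\theta$ with $n_j\to\infty$. Put $c_j=c_{p_j/n_j}$ and $c_\infty=c(\theta)$. By (M1), $c_j\to c_\infty$.

For $j\le\infty$, let $\beta_j$ be the $\beta$-fixed point of $Q_{c_j}$ and $\kappa_j$ its multiplier. It is repelling, since $\theta\ne0$. Let $\psi_j$ be the entire function with
$$\psi_j(\kappa_jw)=Q_{c_j}(\psi_j(w)),\qquad\psi_j(0)=\beta_j,\qquad\psi_j'(0)=1.$$
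Then $\psi_j\to\psi_\infty$ locally uniformly.

Let $E_\infty$ be the set of $w$ such that $\psi_\infty(\kappa_\infty^iw)=\beta_\infty$ for some $i\in\mathbb Z$. It is dense in $\psi_\infty^{-1}(J_{c_\infty})$. For finite $j$ define $E_j$ in the same way, with the additional requirement that $\psi_j(\kappa_j^iw)\notin A_1$ for all $i\in\mathbb Z$. Here $A_1$ is the critical value arm of $J_{c_j}$. Note that $\kappa_jE_j=E_j$.

**Lemma 4.1.** *Every $w\in E_\infty$ is a limit of points $w_j\in E_j$.*

*Proof.* By invariance we may assume $\psi_\infty(w)=\beta_\infty$. The critical orbit of $Q_{c_\infty}$ avoids $\beta_\infty$, so $\psi_\infty'(w)\neq0$. Hence there are points $w_j\to w$ with $\psi_j(w_j)=\beta_j$, and $\psi_j$ is univalent on a fixed disc about $w$ for large $j$. Put $w_\infty=w$.

Let $\Omega_j$ be the preimage under $\psi_j$ of the basin of infinity. Its components are simply connected and correspond to the rays landing at $\beta_j$ ([EL], [Hu]). Only the fixed ray lands there, so $\Omega_j$ is connected.

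Let $B_j$ be the Böttcher map. Let $S_j$ be the branch of $\log(B_j\circ\psi_j)$ on $\Omega_j$ which is real on the lift of the fixed ray landing at $0$. Then $S_j(\kappa_j\,\cdot)=2S_j$, and $S_j\to S_\infty$ uniformly on compact subsets of $\Omega_\infty$.

The ends of the fixed rays converge uniformly, because they are generated by fundamental segments in the linearizing discs. Lift them to arcs landing at $w_j$. On such an arc, $\operatorname{Im}S_j$ is a constant in $2\pi\mathbb Z$. By convergence this constant, say $2\pi s$, is independent of $j$ for large $j$. Therefore
$$y_{j,m}=\psi_j(\kappa_j^{-m}w_j)$$
is the landing point of the ray of angle $s/2^m$, for every $m\ge0$.

The rays landing in $A_1$ have angles between those of the two parameter rays which bound the $p_j/n_j$-wake. Since $\theta\ne0$, these angles stay away from $0$ in $\mathbb R/\mathbb Z$. So there is $m_0$, independent of $j$, such that $y_{j,m}\notin A_1$ for $m>m_0$.

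The remaining points $y_{j,m}$ reach $\beta_j$ in at most $m_0$ steps. A point of $A_1$ needs at least $n_j-1$ steps to do so. Hence $w_j\in E_j$ for large $j$. $\square$

*Proof of Theorem 1.1(2) and (3).* Let $\lambda_j\in\mathcal N$ be the tip $b_W(p_j/n_j)$. Then $\lambda_j\to\lambda$, so $K_h(\lambda_j)<K$ for large $j$. By Proposition 3.2, $h(\lambda_j)$ is the corresponding tip of $W'$.

The renormalizations $F$ and $F'$ extend to analytic families. Let $F_j$ and $F_j'$ be their members at $\lambda_j$ and $h(\lambda_j)$. Choose hybrid conjugacies $\phi_j,\phi_j'$ from $Q_{c_j}$ to $F_j,F_j'$. After passing to a subsequence, they converge to conjugacies $\phi_\infty,\phi_\infty'$ from $Q_{c_\infty}$ to $F,F'$. By the uniqueness recalled in §1.2.1, $\phi=\phi_\infty'\circ\phi_\infty^{-1}$ on $J(F)$.

Write $\phi_j,\phi_j'$ in normalized linearizing coordinates at the $\beta$-fixed points, and extend them by the dynamics. We get homeomorphisms $u_j,u_j'$ of $\mathbb C$. They conjugate multiplication by $\kappa_j$ to multiplication by the $\beta$-multipliers $\nu_j,\nu_j'$ of $F_j,F_j'$. Moreover $u_j\to u_\infty$ and $u_j'\to u_\infty'$ locally uniformly.

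By Proposition 3.1 and Lemma 2.2(2), there is a $K$-quasiconformal local isomorphism from $J(F_j)$ to $J(F_j')$. Apply Proposition 2.1 to it, through the conjugacies $\phi_j,\phi_j'$. The iterates used there become holomorphic branches of iterates of $F_j$ and $F_j'$, so they do not change the dilatation. We obtain a $K$-quasiconformal germ $g_j$ at $0$ such that
$$g_j(u_j(w))=u_j'(w)\qquad\text{for all small }w\in E_j.$$

For fixed large $j$, the maps $\zeta\mapsto(\nu_j')^mg_j(\nu_j^{-m}\zeta)$ satisfy the same identity on discs which exhaust $\mathbb C$ as $m\to\infty$. They form a normal family, since $E_j$ contains $0$ and, by Lemma 4.1, a nonzero point. A limit $G_j$ is a $K$-quasiconformal homeomorphism of $\mathbb C$ with $G_j\circ u_j=u_j'$ on all of $E_j$.

Now let $j\to\infty$. By Lemma 4.1, a subsequence of the $G_j$ converges to a $K$-quasiconformal map $G$ with $G\circ u_\infty=u_\infty'$ on $E_\infty$. By density this identity holds on $\psi_\infty^{-1}(J_{c_\infty})$. Returning to the dynamical planes, $G$ gives a $K$-quasiconformal map near the $\beta$-fixed point of $F$ which agrees with $\phi$ on $J(F)$.

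Any $z\in J(F)$ outside the critical orbit has a regular iterated preimage in this neighbourhood. A suitable branch of $(F')^m\circ G\circ F^{-m}$ is then $K$-quasiconformal near $z$ and agrees with $\phi$ on $J(F)$. This proves (2).

The map $F$ has an indifferent fixed point, so its critical orbit is infinite and contains no periodic point. Since $J(F)$ is connected, each of its points lies in arbitrarily small nondegenerate subcontinua. So (3) follows from (2) and Lemma 1.1 on letting $K\downarrow K_h(\lambda)$. $\square$

## 5 Extension of the denominator to a real invariant

A quadratic rational map with an attracting fixed point of multiplier $\mu$ and connected Julia set has a quadratic-like restriction, whose filled Julia set is the complement of the basin. For each $\mu\in\mathbb D$ and $c\in\mathcal M$ there is exactly one such map hybrid equivalent to $Q_c$, up to conjugacy respecting the attracting point. It depends holomorphically on $\mu$ and continuously on $(\mu,c)$ ([GK], [BB]).

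For $c\ne1/4$, let $\rho$ and $\kappa$ be the multipliers of its $\alpha$- and $\beta$-fixed points, and put
$$X=\frac1{1-\rho},\qquad Y=\frac1{1-\mu},\qquad Z=\frac1{1-\kappa}.$$
The index formula reads $X+Y+Z=1$. We regard $X=X(Y,c)$ as a holomorphic function of $Y$ in the half-plane $\mathbb H=\{\operatorname{Re}Y>1/2\}$.

If $c\in\overline{H_0}$, then $X$ does not depend on $Y$, and $\operatorname{Re}X\ge1/2$. The value $Y=1$ corresponds to polynomials, where $X(1,c)=1/\sqrt{1-4c}$. This has positive real part, because $\mathcal M$ does not meet $(1/4,\infty)$.

**Lemma 5.1.** *If $c\in\mathcal M\setminus\overline{H_0}$, then $0<\operatorname{Re}X(Y,c)<1/2$ for all $Y\in\mathbb H$.*

*Proof.* Both fixed points are repelling. So $\operatorname{Re}X<1/2$, and
$$\omega(Y)=\tfrac12-\operatorname{Re}Z=\operatorname{Re}X+\operatorname{Re}Y-\tfrac12$$
is a positive harmonic function on $\mathbb H$.

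We claim that $X$ is bounded for real $Y\ge1$, that is, for $0\le\mu<1$. For such $\mu$, the map on the basin is conjugate to $(z^2+t)/(1+tz^2)$ on $\mathbb D$, with $0\le t<1/3$. The derivative of this Blaschke product has modulus less than $4$ on the circle.

Let $c\in L_{H_0}(p/n)$. The accesses to $\alpha$ from the basin correspond to a cycle of period $n$ on the circle, with multiplier $m<4^n$. Petersen's form of the Pommerenke–Levin–Yoccoz inequality [P] says that some logarithm $\Lambda$ of $\rho$ satisfies
$$\Bigl|\Lambda-\frac{2\pi ip}n\Bigr|^2\le\frac{2\log m}{n^2}\operatorname{Re}\Lambda\le\frac{2\log4}{n}\operatorname{Re}\Lambda .$$
This describes a closed disc disjoint from $2\pi i\mathbb Z$. So $\rho$ stays away from $1$, which proves the claim.

Thus $\omega(Y)/Y\to1$ as $Y\to+\infty$ along the real axis. By the Herglotz representation, $\omega(Y)\ge\operatorname{Re}Y-\frac12$ on $\mathbb H$, that is, $\operatorname{Re}X\ge0$. The inequality is strict at $Y=1$, and hence everywhere. $\square$

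*Proof of Theorem 1.2.* The map $R_{\sigma,\rho}$ has multiplier $\rho$ at $0$ and $\mu$ at $\infty$, and $|\mu|<1$. Let $X,Y,Z$ be the indices of $0$, $\infty$ and the third fixed point. The family is then described by
$$\operatorname{Re}X>0,\qquad Y=1+(\sigma-1)X,\qquad Z=-\sigma X.\tag{5.1}$$

For $c\in\mathcal M\setminus\{1/4\}$, consider the map
$$\Phi_c(Y)=1+(\sigma-1)X(Y,c).$$
By Lemma 5.1, it is either a constant in $\mathbb H$, or it maps $\mathbb H$ into the strip $3/4<\operatorname{Re}Y<\sigma+1$. The inclusion of this strip in $\mathbb H$ contracts hyperbolic metrics by a uniform factor. So $\Phi_c$ has a unique fixed point $Y(c)$, which depends continuously on $c$.

Let $\rho(c)$ be the corresponding $\alpha$-multiplier. Then (5.1) holds. So $R_{\sigma,\rho(c)}$ is hybrid equivalent to $Q_c$, and $\rho(c)\in\mathcal M^\sigma$.

Conversely, let $\rho\in\mathcal M^\sigma\setminus\{1\}$. Then $R_{\sigma,\rho}$ is hybrid equivalent to some $Q_c$, and $c\ne1/4$ because its fixed points are distinct. The index of $\alpha$ has positive real part, while $\operatorname{Re}Z<0$ by (5.1). So $\alpha=0$ and $\rho=\rho(c)$. Hence $c\mapsto\rho(c)$ is a continuous bijection from $\mathcal M\setminus\{1/4\}$ onto $\mathcal M^\sigma\setminus\{1\}$.

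It remains to show that $\rho(c)\to1$ as $c\to1/4$. Otherwise $X(Y(c),c)$ is bounded along a sequence, and $Y(c)$ stays in a compact subset of $\mathbb H$. The function $X(\cdot,c)$ is constant or takes values in a fixed strip. By the Schwarz lemma, $X(1,c)=1/\sqrt{1-4c}$ is then bounded too, which is false.

So straightening extends to a homeomorphism $\mathcal M^\sigma\to\mathcal M$. Quadratic-like restrictions persist under perturbation, so $\mathcal M^\sigma$ is a copy, with main component $\mathbb D$. The last equation of (5.1) says that the left-hand side of (1.1) vanishes identically. Thus the slope is $\sigma$, and Corollary 1.1 completes the proof. $\square$

## References

[BB] G. Bassanelli, F. Berteloot, *Lyapunov exponents, bifurcation currents and laminations in bifurcation loci*, Math. Ann. 345 (2009).

[BF] B. Branner, N. Fagella, *Homeomorphisms between limbs of the Mandelbrot set*, J. Geom. Anal. 9 (1999).

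[DH1] A. Douady, J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay (1984–85).

[DH2] A. Douady, J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985).

[EL] A. Eremenko, G. Levin, *Periodic points of polynomials*, Ukrainian Math. J. 41 (1989).

[GK] L. Goldberg, L. Keen, *The mapping class group of a generic quadratic rational map and automorphisms of the 2-shift*, Invent. Math. 101 (1990).

[Ha] P. Haïssinsky, *Modulation dans l'ensemble de Mandelbrot*, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press (2000).

[Hu] J. H. Hubbard, *Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz*, in: Topological Methods in Modern Mathematics, Publish or Perish (1993).

[J] W. Jung, *Homeomorphisms of the Mandelbrot set*, arXiv:math/0312279.

[LP1] L. Lomonaco, C. L. Petersen, *On quasi-conformal (in-)compatibility of satellite copies of the Mandelbrot set: I*, Invent. Math. 210 (2017); arXiv:1505.05422.

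[LP2] L. Lomonaco, C. L. Petersen, *On qc compatibility of satellite copies of the Mandelbrot set: II*, arXiv:2504.16195.

[Lu] Y. Luo, *On the inhomogeneity of the Mandelbrot set*, arXiv:1808.10408.

[Ly] M. Lyubich, *Feigenbaum–Coullet–Tresser universality and Milnor's hairiness conjecture*, Ann. of Math. 149 (1999).

[Mi] J. Milnor, *Periodic orbits, external rays and the Mandelbrot set: an expository account*, Astérisque 261 (2000).

[P] C. L. Petersen, *On the Pommerenke–Levin–Yoccoz inequality*, Ergodic Theory Dynam. Systems 13 (1993).

[S] D. Schleicher, *On fibers and local connectivity of Mandelbrot and Multibrot sets*, Proc. Sympos. Pure Math. 72, Part 1 (2004).

[T] Tan Lei, *Similarity between the Mandelbrot set and Julia sets*, Comm. Math. Phys. 134 (1990).

[Th] W. Thurston, *On the geometry and dynamics of iterated rational maps*, in: Complex Dynamics: Families and Friends, A K Peters (2009).
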